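\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\smallskip\noindent{\it Proof : }}
\newcommand{\pff}{\hfill$\Box$\smallskip}

\newtheorem{defi}{Definition}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}

\begin{document}

\title{A NON-HILBERTIAN BANACH SPACE WHOSE SUBSPACES WITH A BASIS ARE ALL HILBERTIAN}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}{\em We construct a separable reflexive Banach space, not isomorphic to $\ell_2$, in which every infinite-dimensional subspace with a Schauder basis is isomorphic to $\ell_2$. More precisely, a subspace with basis constant $K$ is $CK^4$-isomorphic to a Hilbert space. This answers a question of Pe\l czy\'nski, and shows that the ergodic conjecture of Ferenczi and Rosendal fails if only subspaces with a basis are counted. The same space has property $(H)$ without being a weak Hilbert space, which settles a problem left open by Pisier.}
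\end{abstract}

Call a Banach space {\em Hilbertian} if it is isomorphic to a Hilbert space. Must a non-Hilbertian space contain a non-Hilbertian subspace with a Schauder basis? This question is attributed to A. Pe\l czy\'nski (see \cite{CRF}), and it lies behind the problem of counting the subspaces of a Banach space. By the theorems of W.T. Gowers \cite{Go} and of R. Komorowski and N. Tomczak-Jaegermann \cite{KT}, $\ell_2$ is the only space isomorphic to all its infinite-dimensional subspaces. V. Ferenczi and C. Rosendal \cite{FR} called a separable space {\em ergodic} if the relation $E_0$ of eventual agreement on $2^\N$ Borel reduces to isomorphism between its subspaces, and conjectured that every non-Hilbertian separable space is ergodic. Their arguments, like those of Gowers, begin by passing to a subspace with a basis. Pe\l czy\'nski's question is whether this can be done without losing the hypothesis. We show that it cannot.

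All spaces are real and all subspaces are closed. We write $d(F)$ for the Banach-Mazur distance from $F$ to a Hilbert space. The {\em constant} of a finite or infinite basis is the supremum of the norms of its partial sum projections. A space is {\em asymptotically Hilbertian} if there is $D$ such that, for each $k$, some subspace of finite codimension has $d(F)\leq D$ for all its $k$-dimensional subspaces $F$.

R. Anisca \cite{A} proved that separable asymptotically Hilbertian spaces are ergodic unless they are Hilbertian. W. Cuellar Carrera \cite{Cu} proved that a non-ergodic space has type $p$ and cotype $q$ for all $p<2<q$, and N. de Rancourt and O. Kurka \cite{RK} settled the case of Orlicz sequence spaces. Cuellar Carrera, de Rancourt and Ferenczi \cite{CRF} adapted Gowers' dichotomies to non-Hilbertian subspaces. They work with finite dimensional decompositions: Mazur's argument finds a non-Hilbertian subspace with such a decomposition in every non-Hilbertian space, but gives no control of bases in the summands. They conjectured that every non-ergodic non-Hilbertian separable space has a non-Hilbertian subspace with an unconditional basis.

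\bigskip

A related question comes from the local theory. Following G. Pisier \cite{P1}, $X$ is a {\em weak Hilbert space} if there is $D$ such that every finite-dimensional $E\subset X$ contains a subspace $F$, $D$-complemented in $X$, with $\dim F\geq \dim E/D$ and $d(F)\leq D$. The space $X$ has {\em property $(H)$} if for every $K$ there is $D$ such that
$$D^{-1}\sqrt n\leq \|x_1+\dots+x_n\|\leq D\sqrt n$$
for every normalized $K$-unconditional sequence $x_1,\dots,x_n$ in $X$. Pisier proved that the dual of a weak Hilbert space is weak Hilbert and that weak Hilbert spaces have $(H)$. He left open whether $(H)$ characterizes them. N.J. Nielsen and N. Tomczak-Jaegermann \cite{NT} proved that it does for Banach lattices.

One example answers both questions. Throughout, $C$ denotes an absolute constant whose value may change from line to line.

\begin{theo}\label{main}
Let $g:\N\to[1,\infty)$ be non-decreasing and unbounded. There is a Banach space $X$, an $\ell_2$-sum of finite-dimensional spaces, such that:

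(i) if a subspace $F$ of $X$, of finite or infinite dimension, has a basis with constant $K$, then $d(F)\leq CK^4$;

(ii) $X^*$ fails $(H)$, so $X$ is not Hilbertian and is not even a weak Hilbert space;

(iii) $X$ is asymptotically Hilbertian, and $d(F)\leq Cg(k)$ for every $k$-di\-men\-sion\-al subspace $F$ of $X$.
\end{theo}

The closest earlier results are the finite-dimensional spaces with large basis constant of E.D. Gluskin \cite{Gl} and S.J. Szarek \cite{S1}, and Szarek's $\ell_2$-sum of finite-dimensional spaces without a basis \cite{S2}. Those theorems concern one space at a time. Here bases have to be excluded from all non-Hilbertian subspaces at once.

The idea is as follows. A vector $a$ of small $\ell_1$-norm is recorded, by random maps, in a succession of Euclidean spaces $H_t$ of rapidly increasing dimension. The amplitude doubles at each step, but the whole record is given only the norm of $a$. This makes $X$ non-Hilbertian (Lemma \ref{few} to Proposition \ref{dual}). A subspace which contains many such records almost contains some $H_t$, and its operators act on $H_t$ almost as scalars. The projections of a basis would have to pass from the scalar $0$ to the scalar $1$ by steps of rank one, which is impossible (Definition \ref{spread} to Proposition \ref{basis}). We then show that such records are the only way for a subspace to be far from Euclidean (Proposition \ref{local}). The consequences are drawn in Corollaries \ref{count} and \ref{propH}.

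\bigskip

We write $|\cdot|$ for Euclidean norms. For $a\in\R^m$ we write $a(j)$ for the coordinates, $|a|_1$ for the $\ell_1$-norm and $a\one_S$ for the restriction to a set $S$. The unit vector basis of $\R^m$ is $(e_j)$. The trace class norm of an operator between Euclidean spaces is $\|\cdot\|_{\tr}$.

A {\em random vector} is a function on a finite set $\Omega$ with the uniform probability. If $Y$, $Z$ and $a$ take values in a normed space, in a Euclidean space and in $\R^m$ respectively, we put
$$\|Y\|=\big(\E_\omega\|Y(\omega)\|^2\big)^{1/2},\qquad \|Z\|_2=(\E|Z|^2)^{1/2},\qquad \|a\|_{2,1}=(\E|a|_1^2)^{1/2}.$$
An operator $A$ on the scalar space $L_2(\Omega)$ acts on random vectors through its matrix. This action commutes with linear maps applied to the values. In particular, if $Y$ takes values in a subspace $F$, so does $AY$. Also $\|AZ\|_2\leq\|A\|\,\|Z\|_2$.

The proof of (i) uses two classical results. The first is Kwapie\'n's criterion (\cite{Kw}, see also \cite{P2}, Chapter 2): $d(F)\leq D$ as soon as $\|OY\|\leq D\|Y\|$ for every $\Omega$, every $F$-valued random vector $Y$ and every orthogonal operator $O$ on $L_2(\Omega)$. The second is L\'evy's inequality \cite{MS}: if $\gamma$ is uniformly distributed on the unit sphere of $\R^M$ and $f$ is $2$-Lipschitz there, then $|f(\gamma)-\E f(\gamma)|>\eta$ with probability at most $2\exp(-cM\eta^2)$, where $c>0$ is absolute.

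For integers $t\geq t_0$ put
$$N_t=2^{10^{4t}},\qquad M_t=N_t^{100},\qquad \eta_t=N_t^{-25},\qquad \theta_t=N_t^{-10},$$
so that $N_{t+1}=M_t^{100}$. Here $t_0\geq3$ is an absolute constant, large enough for the numerical inequalities below. They all hold for large $t$, since $C^t$ is eventually smaller than any fixed positive power of $N_t$.

Partition $\{t: t\geq t_0\}$ into finite intervals $I$, called {\em runs}, such that
$$|I|\to\infty,\qquad |I|\leq\min I,\qquad 2^{|I|-1}\leq g(N_{\min I}).$$
Let $t^*$ be the last element of the run of $t$, so $t^*\leq 2t$. Write $s\preceq t$ if $s\leq t$ and $s$ is in the same run as $t$. Put $m_t=M_{t^*}$, which depends only on the run. Let $H_t$ be the Euclidean space $\R^{M_t}$.

We first choose the maps which do the recording.

\begin{lemm}\label{few}
Let $(v_j)$ be finitely many vectors of norm at most $1$ in a Euclidean space, with $|\ip{v_j}{v_k}|\leq\eta$ for $j\neq k$. If $|v|\leq1$, $\vartheta>0$ and $\vartheta^2\geq2\eta$, then $|\ip{v_j}{v}|>\vartheta$ for at most $2\vartheta^{-2}$ indices $j$.
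\end{lemm}

\pf Suppose there are $n\geq 1$ such indices. Summing over them with suitable signs gives $n\vartheta\leq|\sum\pm v_j|\leq(n+n^2\eta)^{1/2}$. Hence $\vartheta^2\leq 1/n+\vartheta^2/2$. \pff

\begin{lemm}\label{random}
Let $t<t^*$, and write $M,m,\eta,\theta$ for $M_t,m_t,\eta_t,\theta_t$. Let $(u_i)$ be the unit vector basis of $H_t$. There are unit vectors $\gamma_1,\dots,\gamma_m$ in $H_t$ with the following properties.

(a) $|\ip{\gamma_j}{\gamma_k}|\leq\eta$ for $j\neq k$, and $|\ip{\gamma_j}{u_i}|\leq\eta$ for all $j,i$.

(b) For every contraction $\Lambda:H_t\to H_t$ there is a set $B$ with $|B|\leq M^5$ such that
$$\Big|\ip{\gamma_j}{\Lambda\gamma_k}-\delta_{jk}\frac{\tr\Lambda}{M}\Big|\leq\theta\quad\mbox{for all $j\notin B$ and all $k$.}$$

(c) For every contraction $\Lambda:\R^m\to H_t$ there is a set $B$ with $|B|\leq M^5$ such that $|\ip{\gamma_j}{\Lambda e_k}|\leq\theta$ for all $j\notin B$ and all $k$.
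\end{lemm}

\pf Take the $\gamma_j$ independent and uniformly distributed on the sphere. Let $\rho=2\exp(-cM\eta^2)=2\exp(-c\sqrt M)$. Since $\log m\leq100\cdot10^{8t}$, we have $m^2\rho\leq e^{-2}$. By L\'evy's inequality, (a) fails with probability at most $2m^2\rho<1/2$.

Let $\Delta_\Lambda(j,k)$ be the expression inside the absolute value in (b). Call $(j,k)$ {\em bad} for $\Lambda$ if $|\Delta_\Lambda(j,k)|>\eta$. For a fixed contraction $\Lambda$, each pair is bad with probability at most $\rho$. Indeed, for $j=k$ we apply L\'evy's inequality to $\ip{\gamma}{\Lambda\gamma}$, whose mean is $\tr\Lambda/M$, and for $j\neq k$ we first condition on $\gamma_k$. These events are independent for pairs whose sets $\{j,k\}$ are disjoint.

Fix an $\eta$-net in the set of contractions of $H_t$, of cardinality at most $(3/\eta)^{M^2}\leq e^{M^3}$. The probability that some element of the net has $M^3$ disjoint bad pairs is at most $e^{M^3}(m^2\rho)^{M^3}\leq e^{-M^3}$. So we may fix the $\gamma_j$ so that this does not happen and (a) holds.

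Let $\Lambda$ be in the net. A maximal disjoint family of bad pairs gives a set $B_0$, with $|B_0|\leq2M^3$, which meets every bad pair. Let $B$ consist of $B_0$ and of all $j$ such that $|\ip{\gamma_j}{\Lambda\gamma_k}|>\theta/2$ for some $k\in B_0$. By Lemma \ref{few}, each $k$ contributes at most $8\theta^{-2}\leq M$ indices, so $|B|\leq M^5$. If $j\notin B$, then $|\Delta_\Lambda(j,k)|\leq\theta/2$, whether or not $k\in B_0$. Passing from the net to an arbitrary contraction costs at most $2\eta\leq\theta/2$. This proves (b).

In (c) we have $\sum_k|\Lambda e_k|^2\leq M$, so $|\Lambda e_k|>\theta$ for at most $M\theta^{-2}\leq M^2$ indices $k$. By Lemma \ref{few}, each of these has $|\ip{\gamma_j}{\Lambda e_k}|>\theta$ for at most $M$ indices $j$. Let $B$ be the set of all these $j$. \pff

For $t<t^*$, define $\Gamma_t:\R^{m_t}\to H_t$ by $\Gamma_te_j=\gamma_j$, with the vectors of Lemma \ref{random}. For $t=t^*$ we have $H_t=\R^{m_t}$, and we let $\Gamma_t$ be the identity. On $\R^{m_t}$ we use the norm
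$$|a|_{(t)}=\max\big(|a|,\ N_t^{-1/2}|a|_1\big).$$
It equals $|a|$ if $a$ has at most $N_t$ non-zero coordinates. By (a), for every $t$,
\begin{equation}\label{coh}
|\ip{\Gamma_ta}{\Gamma_ta'}-\ip{a}{a'}|\leq\eta_t|a|_1|a'|_1,\qquad |\Gamma_ta|\leq|a|+\theta_t|a|_1 .
\end{equation}
In particular $|\Gamma_ta|\leq2|a|_{(s)}$ for $s\preceq t$.

Let $V$ be the algebraic direct sum of the $H_t$, with coordinate projections $\pi_t$. Define $J_s:\R^{m_s}\to V$ by
$$J_sa=\sum_{t=s}^{s^*}2^{t-s}\,\Gamma_ta .$$
In formulas which link $t$ to $t\pm1$ or $t-2$, a vector or a map $J$ whose index falls outside the run of $t$ is understood to be $0$. With this convention,
\begin{equation}\label{push}
J_t=\Gamma_t+2J_{t+1}.
\end{equation}

\begin{defi}\label{space}
For $x\in V$ let
$$\|x\|=\inf\Big\{\Big(\sum_t|h_t|^2+\sum_t|a_t|_{(t)}^2\Big)^{1/2}:\ x=\sum_t(h_t+J_ta_t)\Big\},$$
the infimum being over finite sums with $h_t\in H_t$ and $a_t\in\R^{m_t}$. The space $X$ is the completion of $V$ for this norm.
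\end{defi}

A representation of $x$ splits into independent representations on the runs, each of which involves finitely many dimensions. So the infimum is attained. For an optimal representation we have
\begin{equation}\label{coord}
\pi_tx=h_t+\Gamma_t\bar a_t,\quad\mbox{where}\quad \bar a_t=\sum_{s\preceq t}2^{t-s}a_s,\qquad |\bar a_t|_1\leq2\sqrt{N_t}\,\|x\|.
\end{equation}
If $I$ is the run of $t$, it follows that
\begin{equation}\label{crude}
|\pi_tx|\leq2^{t-\min I+3}\|x\|\leq2^t\|x\|.
\end{equation}
So $\|\cdot\|$ is indeed a norm, and $X$ is the $\ell_2$-sum of the finite-dimensional spaces $X_I=\bigoplus_{t\in I}H_t$. On $X_I$ we have $\|x\|\leq|x|\leq2^{|I|+3}\|x\|$, so
\begin{equation}\label{run}
d(X_I)\leq2^{|I|+3}.
\end{equation}

\begin{prop}\label{dual}
The space $X^*$ fails $(H)$.
\end{prop}

\pf Let $I=[p,q]$ be a run and $m=M_q$. For $v\in\R^m$ let $f_v(x)=\ip{\pi_qx}{v}$. Since $\pi_qJ_sa=2^{q-s}a$ for $s\in I$, the definition of the norm gives
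$$\|f_v\|^2=|v|^2+\sum_{s\in I}4^{q-s}\sup\{\ip{a}{v}^2:|a|_{(s)}\leq1\}.$$
This is invariant under permutations and changes of sign of the coordinates of $v$. So the $f_{e_j}$ form a $1$-unconditional sequence, and they have a common norm, which is at least $2^{q-p}$. On the other hand
$$\Big\|\sum_{j\leq m}f_{e_j}\Big\|^2\leq m+\sum_{s\in I}4^{q-s}N_s\leq2m .$$
After normalization the sum has norm at most $2^{p-q}\sqrt{2m}$, and $q-p$ is unbounded. \pff

\bigskip

We turn to operators on subspaces of $X$. Given a $V$-valued random vector $Y$, we always choose an optimal representation of each of its values. This gives random vectors $h_t$, $a_t$, $\bar a_t$, and numbers
$$\mu_t=\E\big(|h_t|^2+|a_t|_{(t)}^2\big)\quad\mbox{with}\quad\sum_t\mu_t=\|Y\|^2.$$

\begin{defi}\label{spread}
Let $t<t^*$. A random vector $b$ in $\R^{m_t}$ is {\em $t$-spread} if
$$\|b\|_2=1,\qquad\|b\|_{2,1}\leq N_t,\qquad\|b(j)\|_2\leq M_t^{-10}\ \mbox{ for all }j.$$
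For such a $b$, and a $V$-valued random vector $Y$ on the same $\Omega$, put
$$\lambda_b(Y)=\E\ip{\pi_tY}{\Gamma_tb}.$$
\end{defi}

Until the end of Proposition \ref{basis} we fix $t$ and $b$. We drop the index $t$ from $N,M,\eta,\theta,\Gamma$, and write
$$\lambda=\lambda_b,\qquad \zeta=\Gamma b,\qquad \eps=2\theta N^2=2N^{-8}.$$
To a random vector $Z$ with values in any vector space we attach the linear map $R_Z$ from $H_t$ into that space given by
$$R_Zv=M\,\E\big[\ip{\zeta}{v}Z\big].$$
Its range lies in the span of the values of $Z$, and $R_{TZ}=TR_Z$ for linear $T$.

\begin{lemm}\label{trace}
If $a$ is a random vector in $\R^{m_t}$ with $\|a\|_{2,1}\leq N$, then
$$\big\|R_{\Gamma a}-\E\ip{a}{b}\,Id\big\|_{\tr}\leq\eps M\quad\mbox{and}\quad\|R_a\|_{\tr}\leq\eps M .$$
Consequently, if $Q'$ is an orthogonal projection on $H_t$ of rank at most $4\eps M$, then for every $V$-valued $Y$,
\begin{equation}\label{lowrank}
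|\E\ip{\pi_tY}{Q'\zeta}|\leq\|Y\|.
\end{equation}
\end{lemm}

\pf For a contraction $\Lambda$ of $H_t$, in the notation of the proof of Lemma \ref{random},
$$\frac1M\tr\Big(\Lambda\big(R_{\Gamma a}-\E\ip{a}{b}\,Id\big)\Big)=\sum_{j,k}\E[b(j)a(k)]\,\Delta_\Lambda(j,k).$$
Let $B$ be given by Lemma \ref{random}(b). The terms with $j\notin B$ contribute at most $\theta\,\E(|b|_1|a|_1)\leq\theta N^2$. Since $|\Delta_\Lambda|\leq2$, those with $j\in B$ contribute at most $2M^5M^{-10}N\leq\theta N^2$. Trace duality gives the first inequality. The second is proved in the same way from Lemma \ref{random}(c), with $\ip{\gamma_j}{\Lambda e_k}$ in place of $\Delta_\Lambda(j,k)$.

Taking $a=b$ we get $\|R_\zeta-Id\|_{\tr}\leq\eps M$. Hence $\|Q'\zeta\|_2^2=\tr(Q'R_\zeta)/M\leq5\eps$. By (\ref{crude}), the left side of (\ref{lowrank}) is at most $2^t\sqrt{5\eps}\,\|Y\|\leq\|Y\|$. \pff

For a linear map $R:H_t\to V$ put
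$$\|R\|_*=\Big(\frac1M\sum_{i\leq M}\|Ru_i\|^2\Big)^{1/2},\qquad \Tr R=\frac1M\tr(\pi_tR).$$
By (\ref{coord}) and Lemma \ref{random}(a), $|\ip{\pi_tx}{u_i}|\leq(1+2\eta\sqrt N)\|x\|\leq2\|x\|$. Therefore
\begin{equation}\label{Tr}
|\Tr R|\leq2\|R\|_* .
\end{equation}
The next lemma says that, off a subspace of small dimension, $R_Y$ is a bounded perturbation of a multiple of the inclusion of $H_t$ in $V$. The multiple itself may be very large.

\begin{lemm}\label{scalar}
Let $Y$ be $V$-valued with $\|Y\|\leq1$. There are a scalar $\sigma$ and an orthogonal projection $Q$ on $H_t$ such that $Id-Q$ has rank at most $4\eps M$ and
$$\|R_YQ-\sigma Q\|_*\leq11 .$$
\end{lemm}

\pf Put $a=\bar a_t$ and $\sigma=\E\ip{a}{b}$. By (\ref{coord}), $\|a\|_{2,1}\leq N$. By (\ref{push}),
$$Y=Y'+\Gamma a+2J_{t+1}a+\sum_{s\geq t}h_s+\sum_{s>t}\Gamma_sa_s+2\sum_{s>t}J_{s+1}a_s,$$
where $Y'$ takes values in $\bigoplus_{s<t}H_s$, a space of dimension at most $N\leq\eps M$.

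An operator of trace class norm at most $\eps M$ is contractive on a subspace of codimension at most $\eps M$. So by Lemma \ref{trace} there is a subspace of $H_t$, of codimension at most $4\eps M$, on which
$$R_{Y'}v=0,\qquad|R_{\Gamma a}v-\sigma v|\leq|v|,\qquad|R_av|\leq|v|,\qquad|R_\zeta v-v|\leq|v|.$$
Let $Q$ be the orthogonal projection onto it. By the last condition, the map $v\mapsto\ip{\zeta}{Qv}$ from $H_t$ to $L_2(\Omega)$ has norm at most $\sqrt{2/M}$. We apply its adjoint to each coordinate of a Euclidean-valued $Z$, and we use the Cauchy-Schwarz inequality for an $\R^m$-valued $a'$. This gives
\begin{equation}\label{bessel}
\frac1M\sum_i|R_ZQu_i|^2\leq2\|Z\|_2^2,\qquad|R_{a'}Qu_i|_1\leq\sqrt{2M}\,\|a'\|_{2,1}.
\end{equation}

We now bound the contribution to $\|R_YQ-\sigma Q\|_*$ of each term in the decomposition of $Y$, using Definition \ref{space}. The term $Y'$ contributes $0$. The term $\Gamma a$, together with $-\sigma Q$, contributes at most $1$. Since $|R_aQu_i|\leq1$ and $|R_aQu_i|_1\leq N\sqrt{2M}\leq\sqrt{N_{t+1}}$, the term $2J_{t+1}a$ contributes at most $2$. By (\ref{bessel}) and $|\Gamma_sa_s|\leq2|a_s|_{(s)}$, the next two sums contribute at most $\sqrt2$ and $2\sqrt2$. Finally, for $t<s<s^*$,
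$$\frac1M\sum_i|R_{a_s}Qu_i|_{(s+1)}^2\leq2\mu_s+\frac{2MN_s}{N_{s+1}}\mu_s\leq3\mu_s ,$$
so the last sum contributes at most $2\sqrt3$. The total is less than $11$. \pff

It follows that the kernel of $\lambda$ is almost invariant under all operators on all subspaces.

\begin{prop}\label{kernel}
Let $F\subset V$ be a finite-dimensional subspace and $T$ an operator on $F$. If $Y$ is $F$-valued and $\lambda(Y)=0$, then $|\lambda(TY)|\leq115\,\|T\|\,\|Y\|$.
\end{prop}

\pf Assume $\|Y\|=1$ and take $\sigma$ and $Q$ from Lemma \ref{scalar}. For any $V$-valued $Z$ we have $\Tr(R_ZQ)=\E\ip{\pi_tZ}{Q\zeta}$. So by (\ref{lowrank}),
\begin{equation}\label{compare}
|\lambda(Z)-\Tr(R_ZQ)|\leq\|Z\|.
\end{equation}
With $Z=Y$ this gives $|\Tr(R_YQ)|\leq1$. By (\ref{Tr}), $|\Tr(R_YQ)-\sigma\Tr Q|\leq22$. As $\Tr Q\geq1/2$, we get $|\sigma|\leq46$. Since $\|Q\|_*\leq1$, it follows that $\|R_YQ\|_*\leq57$.

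The map $R_YQ$ takes its values in $F$, so $T$ may be applied to it, and $\|R_{TY}Q\|_*=\|TR_YQ\|_*\leq57\|T\|$. We conclude by (\ref{Tr}) and by (\ref{compare}) with $Z=TY$. \pff

\begin{prop}\label{basis}
Let $F\subset V$ be a finite-dimensional subspace and let $Y$ be $F$-valued.

(a) If $\dim\pi_t(F)\leq N$, then $|\lambda(Y)|\leq\|Y\|$.

(b) If $F$ has a basis with constant $K$, then $|\lambda(Y)|\leq1300K^2\|Y\|$.
\end{prop}

\pf Part (a) is (\ref{lowrank}) for the projection onto $\pi_t(F)$.

For (b), we may assume $\|Y\|=1$ and $\lambda(Y)\geq4K$. Let $0=P_0,P_1,\dots,P_n=Id$ be the partial sum projections. Applying (a) to the one-dimensional range of $P_i-P_{i-1}$, we get $|\lambda(P_iY)-\lambda(P_{i-1}Y)|\leq2K$. So one of the projections, say $P$, satisfies $|\lambda(PY)-\lambda(Y)/2|\leq K$. Then $\alpha=\lambda(PY)/\lambda(Y)$ lies in $[1/4,3/4]$.

Put $Z=PY-\alpha Y$. We have $\lambda(Z)=0$, $\|Z\|\leq2K$ and $PZ=(1-\alpha)PY$. By Proposition \ref{kernel},
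$$\frac3{16}\lambda(Y)\leq\alpha(1-\alpha)\lambda(Y)=\lambda(PZ)\leq230K^2,$$
and (b) follows. \pff

\bigskip

It remains to see that the functionals $\lambda_b$ detect every subspace which is far from Euclidean. The difficulty is that each $\lambda_b$ looks at one index $t$, while a random vector may be distributed over arbitrarily many. So we have to cut the random vector into pieces which are concentrated near single indices and still take their values in $F$. We do this with operators on $L_2(\Omega)$.

\begin{prop}\label{local}
Let $F\subset V$ be a finite-dimensional subspace and $L\geq1$. Suppose that $|\lambda_b(Y)|\leq L\|Y\|$ whenever $t<t^*$, $b$ is $t$-spread and $Y$ is $F$-valued. Then $d(F)\leq CL^2$.
\end{prop}

\pf Let $Y$ be $F$-valued with $\|Y\|=1$. Its optimal representation involves finitely many runs, and only indices $t$ in these runs are considered. We shall write $Y=Uy$, where $U$ is a contraction from a Euclidean space into $V$ and $\|y\|_2\leq CL^2$. Then $\|OY\|=\|U(Oy)\|\leq CL^2$ for every orthogonal $O$, and Kwapie\'n's criterion gives the result.

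\smallskip\noindent{\it The factorization.} For each $t$ let
$$S_t=\Big\{j\leq m_t:\ \sum_{s\preceq t^*}\|a_s(j)\|_2^2>1/N_t\Big\}.$$
These sets are not random. They increase along each run, and $|S_t|\leq N_t$. Put
$$\beta_t=\bar a_t\one_{S_t^c},\qquad b_t=\bar a_t\one_{S_{t+1}^c}\ \ (t<t^*),\qquad c_t=(a_t+2\beta_{t-1})\one_{S_t}.$$
Since $\bar a_t=a_t+2\bar a_{t-1}$, we have
\begin{equation}\label{rec}
\beta_t=a_t\one_{S_t^c}+2b_{t-1},\qquad c_t=a_t+2\beta_{t-1}-\beta_t .
\end{equation}
By (\ref{coord}) and the definition of $S_{t+1}$,
\begin{equation}\label{small}
\|b_t\|_{2,1}\leq\|\beta_t\|_{2,1}\leq2\sqrt{N_t},\qquad\|b_t(j)\|_2\leq2^tN_{t+1}^{-1/2}\ \mbox{ for all }j.
\end{equation}

Let $\mathcal E$ be the Euclidean sum of the spaces $H_t\oplus\R^{S_t}$. Define $U:\mathcal E\to V$ by $U\big((v_t,w_t)_t\big)=\sum_t(v_t+J_tw_t)$. As $|S_t|\leq N_t$, this is a contraction. Define an $\mathcal E$-valued random vector $y=(y_t)$ by
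$$y_t=(h_t+\Gamma_t\beta_t,\ c_t).$$
For $\phi:\Z\to\R$ write $\phi y=(\phi(t)y_t)_t$. By (\ref{push}) and (\ref{rec}),
$$\Gamma_t\beta_t+J_tc_t=J_ta_t+2J_t\beta_{t-1}-2J_{t+1}\beta_t .$$
Summation by parts therefore gives
\begin{equation}\label{parts}
U(\phi y)=\sum_t\phi(t)(h_t+J_ta_t)+2\sum_t\big(\phi(t)-\phi(t-1)\big)J_t\beta_{t-1}.
\end{equation}
In particular $Uy=Y$. Put
$$\Theta^2=1+\sum_t\|\beta_t\|_2^2 ,$$
which is finite. By (\ref{coh}) and (\ref{small}), $\|y\|_2\leq C\Theta$. We must show that $\Theta\leq CL^2$.

\smallskip\noindent{\it The $y_t$ are nearly uncorrelated.} For $s\in\Z$, let $\Pi_s$ be the orthogonal projection of $L_2(\Omega)$ onto the span of all coordinates of the $y_t$ with $t\leq s$. For $s\geq t_0$ its rank is at most $2M_s$. We claim that
\begin{equation}\label{uncorr}
\sum_t\|\Pi_{t-2}\,y_t\|_2^2\leq C .
\end{equation}

Let $s<s^*$, and let $Z=\sum_jb_s(j)v_j$, where the $v_j$ are fixed vectors of norm at most $1$ in a Euclidean space and $|\ip{v_j}{v_k}|\leq1/N_{s+1}$ for $j\neq k$. Given a unit vector $v$, apply Lemma \ref{few} with $\vartheta=N_{s+1}^{-1/8}$. Treating the exceptional indices separately and using (\ref{small}), we get
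$$\|\ip{Z}{v}\|_2\leq2\vartheta\sqrt{N_s}+2\vartheta^{-2}\,2^sN_{s+1}^{-1/2}\leq N_{s+1}^{-1/10}.$$
So $|\E[\psi Z]|\leq N_{s+1}^{-1/10}$ for every unit vector $\psi$ of $L_2(\Omega)$. Summing over an orthonormal basis of the range of $\Pi_s$ gives
$$\|\Pi_sZ\|_2^2\leq2M_sN_{s+1}^{-1/5}\leq4^{-s}.$$
This applies to $Z=\Gamma_tb_{t-1}$ with $s=t-1$, and to $Z=b_{t-2}\one_{S_t}$ with $s=t-2$. Now by (\ref{rec}),
$$y_t=\Big(h_t+\Gamma_t(a_t\one_{S_t^c}),\ a_t\one_{S_t}+2a_{t-1}\one_{S_t\setminus S_{t-1}}\Big)+\Big(2\Gamma_tb_{t-1},\ 4b_{t-2}\one_{S_t}\Big).$$
The first term has norm at most $C(\mu_t+\mu_{t-1})^{1/2}$. The image of the second under $\Pi_{t-2}$ has norm at most $C2^{-t}$. This proves (\ref{uncorr}).

\smallskip\noindent{\it Cutting $Y$.} Let $r$ be a positive integer, to be chosen at the end. For $\tau\in\Z$ let $\phi_\tau(s)=\max(0,1-|s-\tau|/r)$. For all $s$ and $t$ we have
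\begin{equation}\label{tent}
\begin{gathered}
\sum_\tau\phi_\tau(t)^2\leq2r,\qquad\sum_\tau\big(\phi_\tau(s)-\phi_\tau(t)\big)^2\leq4r,\\
\sum_\tau\big(\phi_\tau(t)-\phi_\tau(t-1)\big)^2=\frac2r .
\end{gathered}
\end{equation}
The operators $D_s=\Pi_s-\Pi_{s-1}$ are mutually orthogonal projections, so
$$A_\tau=\sum_s\phi_\tau(s)D_s$$
is a contraction of $L_2(\Omega)$. Let $z^\tau=A_\tau y-\phi_\tau y$. Since $y_t=\sum_{s\leq t}D_sy_t$,
$$\|z^\tau\|_2^2=\sum_t\sum_{s<t}\big(\phi_\tau(s)-\phi_\tau(t)\big)^2\|D_sy_t\|_2^2 .$$
Sum over $\tau$, and separate the terms with $s=t-1$ from those with $s\leq t-2$. By (\ref{tent}) and (\ref{uncorr}),
\begin{equation}\label{error}
\sum_\tau\|z^\tau\|_2^2\leq\frac2r\|y\|_2^2+4r\sum_t\|\Pi_{t-2}\,y_t\|_2^2\leq C\Big(r+\frac{\Theta^2}r\Big).
\end{equation}

By (\ref{small}), $\E|\beta_{t-1}|_{(t)}^2\leq\|\beta_{t-1}\|_2^2+4N_{t-1}/N_t$, and these numbers have sum at most $\Theta^2$. So (\ref{parts}), Definition \ref{space} and (\ref{tent}) give
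$$\sum_\tau\|U(\phi_\tau y)\|^2\leq4r+\frac{16\,\Theta^2}r .$$
As $A_\tau Y=U(\phi_\tau y)+Uz^\tau$, we obtain
\begin{equation}\label{pieces}
\sum_\tau\|A_\tau Y\|^2\leq C\Big(r+\frac{\Theta^2}r\Big).
\end{equation}
Each $A_\tau Y$ takes its values in $F$.

\smallskip\noindent{\it Applying the hypothesis.} We claim that for every $t<t^*$,
\begin{equation}\label{test}
\|b_t\|_2\leq L\|A_tY\|+2\|h_t\|_2+2\|z^t\|_2+2^{-t}.
\end{equation}
We may assume $\|b_t\|_2\geq2^{-t}$. Then $b=b_t/\|b_t\|_2$ is $t$-spread, by (\ref{small}). Put $\zeta=\Gamma_tb$, so that $\|\zeta\|_2\leq2$ by (\ref{coh}). We have $\pi_tY=h_t+\Gamma_t\beta_t+\Gamma_t(\bar a_t\one_{S_t})$ and $\phi_t(t)=1$. Hence
$$\pi_tA_tY=h_t+\Gamma_t\beta_t+z'+\Gamma_tw,$$
where $z'$ is the $H_t$-component of $z^t$ and $w=A_t(\bar a_t\one_{S_t})$.

The vector $w$ is supported on $S_t$. So $\ip{w}{b}=0$, and
$$\|w\|_{2,1}\leq\sqrt{N_t}\,\|\bar a_t\|_2\leq2^t\sqrt{N_t}\leq N_t .$$
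Also $\E\ip{\beta_t}{b}=\|b_t\|_2$ and $\|\beta_t\|_{2,1}\leq N_t$. Pairing with $\zeta$ and using (\ref{coh}) twice, we get
$$\lambda_b(A_tY)\geq\|b_t\|_2-2\|h_t\|_2-2\|z^t\|_2-2\eta_tN_t^2 .$$
Since $2\eta_tN_t^2\leq2^{-t}$ and $\lambda_b(A_tY)\leq L\|A_tY\|$, (\ref{test}) follows.

By (\ref{rec}), $\Theta^2\leq3+8\sum_t\|b_t\|_2^2$. Square (\ref{test}), sum over $t$, and use (\ref{error}) and (\ref{pieces}). This gives an absolute constant $C_1\geq1$ such that
$$\Theta^2\leq C_1L^2\Big(r+\frac{\Theta^2}r\Big).$$
Taking $r=\lceil2C_1L^2\rceil$, we conclude that $\Theta^2\leq2C_1L^2r\leq CL^4$. \pff

\bigskip

\noindent{\it Proof of Theorem \ref{main} : } For a finite-dimensional $F\subset V$, (i) follows from Proposition \ref{basis}(b) and Proposition \ref{local} with $L=1300K^2$. Since $V$ is dense, a small perturbation of the basis gives the same for any finite-dimensional $F\subset X$. If $F$ has an infinite basis, the estimate holds for the spans of its initial segments. Their union is dense in $F$, so Kwapie\'n's criterion gives $d(F)\leq CK^4$.

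Part (ii) follows from Proposition \ref{dual}, because the dual of a weak Hilbert space has $(H)$.

For (iii), fix $k$ and write $X=X'\oplus_2X''$, where $X'$ is the sum of the $X_I$ with $N_{\min I}<k$. The space $X'$ is finite-dimensional, and $d(X')\leq16g(k)$ by (\ref{run}) and the choice of the runs. Let $F\subset X''\cap V$ have dimension at most $k$. Then $\dim\pi_t(F)\leq N_t$ for every $t$. So $d(F)\leq C$, by Proposition \ref{basis}(a) and Proposition \ref{local} with $L=1$. By perturbation the same holds for all subspaces of $X''$ of dimension at most $k$. Thus $X$ is asymptotically Hilbertian. Finally, every $k$-dimensional subspace of $X$ is contained in $X'\oplus_2F$ for such an $F$. \pff

\bigskip

We return to the number of subspaces.

\begin{coro}\label{count}
The infinite-dimensional subspaces of $X$ with a Schauder basis form a single isomorphism class, that of $\ell_2$. Every subspace of $X$ is either Hilbertian, or is ergodic and has no basis. If $g$ grows slowly enough, all subspaces of $X$ have the metric approximation property.
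\end{coro}

\pf The statements on bases are Theorem \ref{main}(i). By (iii), all subspaces of $X$ are asymptotically Hilbertian, so the non-Hilbertian ones are ergodic by \cite{A}. W.B. Johnson and A. Szankowski \cite{JS} proved that a space has the approximation property if the Euclidean distances of its $k$-dimensional subspaces grow slowly enough with $k$. By (iii) this applies to all subspaces of $X$, for a suitable $g$. For reflexive spaces the approximation property implies the metric one. \pff

So $X$ satisfies the ergodic conjecture, but no family of basic sequences can witness this. It also shows that non-ergodicity cannot be dropped from the conjecture of \cite{CRF} quoted above, even if ``unconditional basis'' is weakened to ``basis''.

Ferenczi and Rosendal observe in \cite{FR} that a space isomorphic to all its infinite-dimensional subspaces with the bounded approximation property is Hilbertian. Recall that a non-Hilbertian space has a non-Hilbertian subspace with a finite dimensional decomposition. It follows that a space is Hilbertian as soon as its infinite-dimensional subspaces with the bounded approximation property are mutually isomorphic. By Corollary \ref{count}, the corresponding statement for subspaces with a basis is false.

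\begin{coro}\label{propH}
Every normalized $K$-unconditional sequence $(x_i)$ in $X$, finite or infinite, satisfies
$$(CK^5)^{-1}\Big(\sum\alpha_i^2\Big)^{1/2}\leq\Big\|\sum\alpha_ix_i\Big\|\leq CK^5\Big(\sum\alpha_i^2\Big)^{1/2}.$$
Hence property $(H)$ does not imply that a space is weak Hilbert, and it does not pass to dual spaces.
\end{coro}

\pf By Theorem \ref{main}(i), the span of the sequence is $CK^4$-isomorphic to a Hilbert space. Average $\|\sum\pm\alpha_ix_i\|^2$ over all signs and use the parallelogram law. Unconditionality costs one more factor $K$. So $X$ has $(H)$, and the rest is Theorem \ref{main}(ii). \pff

Both corollaries rest on a finite-dimensional statement. The spaces $X_I$ are arbitrarily far from Euclidean. Yet for every subspace $F$ of $X_I$, the best constant of a basis of $F$ lies between $C^{-1}d(F)^{1/4}$ and $d(F)$. We have not tried to find the best exponent.

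The example is not self-dual. The functionals in Proposition \ref{dual}, taken over all runs, form an unconditional basis of a non-Hilbertian subspace of $X^*$. So $X$ has a non-Hilbertian quotient with an unconditional basis. The present argument does not decide whether a separable reflexive space must be Hilbertian when all its subspaces with a basis and all its quotients with a basis are.

\paragraph{Acknowledgements}
The use of random vectors to force operators to be nearly scalar, and so to exclude a basis, is due to Gluskin \cite{Gl} and Szarek \cite{S1,S2}. The geometric weights in Definition \ref{space} are modelled on the interpolation norms of \cite{DFJP}. The interplay between $\ell_1$-norms and nearly orthogonal vectors in Lemma \ref{few} and (\ref{coh}) is standard in sparse approximation. The slowly varying cut-offs in Proposition \ref{local} follow the IMS localization method of spectral theory.

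\end{document}
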